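\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\one}{\mathbf{1}}
\numberwithin{equation}{section}

\title{Poisson statistics for integers with $k$ prime factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gallagher deduced from the Hardy--Littlewood conjectures that the number of primes in a random interval of length $\lambda\log x$ is asymptotically Poisson. We prove the corresponding law unconditionally for the integers up to $x$ with exactly $k$ distinct prime factors, whenever $k\asymp\log\log x$. All moments converge, so at the scale of the mean spacing the centered moments, odd and even, are the ones Gorodetsky conjectured for the primes. It follows that consecutive gaps are asymptotically independent exponential variables, and that the extreme values of $\omega$ in intervals of polylogarithmic length behave like those of independent samples. The proof combines an upper bound sieve and Goudout's theorem on almost all short intervals with a sampling and entropy argument.
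\end{abstract}

\section{Introduction}
Write $\omega(n)$ for the number of distinct primes dividing $n$, let $\pi_k(x)$ count the $n\le x$ with $\omega(n)=k$, and put $\delta_k(x)=\pi_k(x)/x$. For $k=z\log\log x$ with $z\asymp1$, the Sathe--Selberg theorem \cite{Sathe,Selberg} gives
\begin{equation}\label{eq:SS}
\delta_k(x)\asymp \frac{z^{-k}(\log x)^{z-1}}{\sqrt{\log\log x}},\qquad \delta_{k+j}(\alpha x)\sim z^{-j}\delta_k(x)
\end{equation}
for fixed $j\in\ZZ$ and $\alpha>0$. These sparse level sets govern the high moments in the Erd\H{o}s--Kac theorem, which Gorodetsky \cite{Gor} showed to be Poisson moments up to an explicit factor. We ask how each level set is arranged along the line.

For the primes the expected answer is a Poisson process. Gallagher \cite{Gallagher} derived this from the Hardy--Littlewood conjectures. Gorodetsky \cite[Conj.~1]{Gor} conjectured, more precisely, that
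\begin{equation}\label{eq:conj}
\EE_{t\le x}\bigg(\pi(t+h)-\pi(t)-\int_t^{t+h}\frac{du}{\log u}\bigg)^m\sim\EE(X(\lambda)-\lambda)^m,\qquad \lambda=\frac{h}{\log x},
\end{equation}
for fixed $m\ge2$ and $0<h=x^{o(1)}$. Here $t$ is uniform in $[0,x]$ and $X(\lambda)\sim\mathrm{Poisson}(\lambda)$. Conditional analogues of Gallagher's theorem for values of binary quadratic forms appear in \cite{FKR,Heimrath}.

Khan \cite{Khan} proved a Poisson spacing law for the integers with $|\omega(n)-\log\log n|\le(\log\log n)^{\varepsilon}$. That set is a union of many levels, so the largest prime factors of $n$ have little effect on membership. On a single level every prime factor matters, and one meets the parity problem. There, building on work of Matom\"aki and Radziwi\l\l\ \cite{MR}, Goudout \cite[Th\'eor\`eme~1]{Goudout} proved the law of large numbers: uniformly for $k\asymp\log\log x$, if $h\le x$ and $h\delta_k(x)\to\infty$, then
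\begin{equation}\label{eq:goudout}
\pi_k(t+h)-\pi_k(t)\sim h\delta_k(x)\qquad\text{for almost all }t\in(x,2x].
\end{equation}
Upper bounds of the right order are known for the joint local laws of $\omega(n+h_1),\dots,\omega(n+h_m)$ \cite{Goudout,Ten}, and several two-point problems have recently been solved asymptotically \cite{TT,Andreevski,Hughes}. A Poisson law requires correlations of every order, averaged over shifts that are at most a power of $\log x$.

\subsection{Results}
We prove the Poisson law on every level $k\asymp\log\log x$.
\begin{thm}\label{thm:main}
Fix $A>1$ and an integer $m\ge2$. Suppose that $1/A\le k/\log\log x\le A$ and that $\lambda:=h\delta_k(x)$ satisfies $0<\lambda\le A$. Then, uniformly as $x\to\infty$,
\[\EE_{t\le x}\big(\pi_k(t+h)-\pi_k(t)-\lambda\big)^m\sim\EE(X(\lambda)-\lambda)^m,\]
and the total variation distance between $\pi_k(t+h)-\pi_k(t)$ and $X(\lambda)$ tends to $0$.
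\end{thm}
We also obtain the joint law of consecutive gaps.
\begin{thm}\label{thm:gaps}
Fix $A>1$ and $\lambda_1,\dots,\lambda_m\ge0$. Suppose that $1/A\le k/\log\log x\le A$, and let $n_1<n_2<\cdots$ be the integers with $\omega(n)=k$. Then, uniformly as $x\to\infty$,
\[\frac1{\pi_k(x)}\#\Big\{i\le\pi_k(x):\ n_{i+j}-n_{i+j-1}>\frac{\lambda_j}{\delta_k(x)}\ \text{ for }1\le j\le m\Big\}\to e^{-\lambda_1-\dots-\lambda_m}.\]
\end{thm}
Neighboring levels turn out to be independent. This determines the extreme values of $\omega$.
\begin{thm}\label{thm:max}
Fix $A>2$. Uniformly for integers $H$ with $(\log x)^{1/A}\le H\le(\log x)^A$ and for all $k$,
\[\PP_{n\le x}\Big(\max_{1\le h\le H}\omega(n+h)<k\Big)=\PP_{n\le x}(\omega(n)<k)^H+o(1)\]
as $x\to\infty$. If moreover $H\le(\log x)^{1-1/A}$, then
\[\PP_{n\le x}\Big(\min_{1\le h\le H}\omega(n+h)>k\Big)=\PP_{n\le x}(\omega(n)>k)^H+o(1).\]
\end{thm}
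The proofs use three properties of the level sets: sieve upper bounds, the estimate \eqref{eq:goudout}, and invariance under exchanging one prime factor for another. They give no rate of convergence.

Several ideas are borrowed. The combination of dilations with entropy is due to Tao \cite{Tao}, and dilations by products of many primes appear in \cite{Pilatte,OpenAI}. Replacing a sparse set by a dense model goes back to Green and Tao \cite{GT}. We build the model by conditioning on a random sample, as in \cite{Montanari}, and we use the small entropy of the sample much as fingerprints are used in the container method \cite{BMS,ST}. The main difficulty here is that the sieve loses a factor $m^{O(m)}$ on $m$-tuples. Lemma~\ref{lem:heavy} overcomes this loss.

\subsection{Remark on the primes}
Theorem~\ref{thm:main} is the analogue of \eqref{eq:conj} for intervals containing $O(1)$ elements on average. By a diagonal argument it remains true if $A$ tends to infinity slowly enough. It therefore covers some sets of density $(\log x)^{-1+o(1)}$ with $k=o(\log\log x)$, as well as some sets sparser than any power of $1/\log x$. We do not prove \eqref{eq:conj} itself, nor its analogue for rapidly growing $\lambda$.

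\subsection*{Structure of paper}
Section~\ref{sec:full} contains two propositions and deduces the theorems from the first. In \S\ref{sec:lemmas} we formulate four lemmas and derive the propositions. The lemmas are proved in \S\ref{sec:proofs}. In \S\ref{sec:origin} we discuss informally where the size of $k$ matters.

\section{Full results}\label{sec:full}
Fix any sequence of pairs $(x,k)$ with $x\to\infty$ and $1/A\le k/\log\log x\le A$. We write $\lim$ for the limit along a non-principal ultrafilter on this sequence. Since the sequence and the ultrafilter are arbitrary, this suffices for uniform statements. Put
\[\delta=\delta_k(x),\qquad z_x=k/\log\log x,\qquad z=\lim z_x.\]
Constants may always depend on $A$ and $z$. Intervals denoted by $I$ or $J$ are bounded, have positive length, and do not depend on $x$.

\begin{proposition}\label{prop:corr}
For any $j_1,\dots,j_m\in\ZZ$ and intervals $I_1,\dots,I_m$,
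\[\lim\EE_{t\le x}\#\{(n_1,\dots,n_m)\text{ distinct}:\ \omega(n_i)=k+j_i,\ \delta(n_i-t)\in I_i\}=\prod_{i=1}^m z^{-j_i}|I_i|.\]
Hence, by the method of moments, the point processes $\{\delta(n-t):\omega(n)=k+j\}$, $j\in\ZZ$, converge jointly to independent Poisson processes of intensities $z^{-j}$.
\end{proposition}

Proposition~\ref{prop:corr} rests on an inequality, for which we need some notation. Let $\mu$ be the probability measure on sequences $(v_p)_p$ of nonnegative integers under which the $v_p$ are independent and $\mu(v_p=i)$ is proportional to $z^{\one_{i\ge1}}p^{-i}$. A set $E$ of positive integers is \emph{local} if, for some fixed $Q$, membership of $n$ depends only on the truncated valuations $\min(v_p(n),Q)$ with $p\le Q$. Then $\mu(E)$ is defined. A \emph{basic set} is a finite union
\[\cS=\bigcup_j\{n\in E_j:\omega(n)=k+j\}\]
with each $E_j$ local, and its \emph{mass} is $\|\cS\|=\sum_j z^{-j}\mu(E_j)$. For a positive integer $d$, the set $d\cS$ is basic and
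\begin{equation}\label{eq:dilate}
\|d\cS\|=\|\cS\|/d.
\end{equation}
Indeed, multiplication by a prime $p$ raises the level by one and multiplies $\mu$ by $z/p$ where $v_p=0$. Where $v_p\ge1$ it preserves the level and multiplies $\mu$ by $1/p$.

We count in multiplicative intervals, which behave well under dilation:
\[N(\cS,I;t)=\#\{n\in\cS:\ \delta x\log(n/t)\in I\}.\]
For $\alpha>0$ and $J\subseteq[\alpha,2\alpha]$, let $\EE_J$ be the average over $t\in xJ$ with respect to $dt/t$.

\begin{proposition}\label{prop:key}
Let $\cS_0,\dots,\cS_l$ be basic sets, let $I_1,\dots,I_l$ be disjoint from $I_0$, and let $r_1,\dots,r_l$ be positive rationals. Let $\phi(t)$ be a fixed real polynomial in the counts $N(\cS_i,I_i;r_it)$, $1\le i\le l$. For $J\subseteq[\alpha,2\alpha]$,
\[\big|\lim\EE_J\,N(\cS_0,I_0;t)\phi(t)\big|\le C\,\alpha|I_0|\,\|\cS_0\|\,\big(\lim\EE_J\,\phi(t)^2\big)^{1/2},\]
where $C$ depends only on $A$ and $z$.
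\end{proposition}
For small $\|\cS_0\|$, Cauchy--Schwarz gives only $\|\cS_0\|^{1/2}$ on the right. The linear bound says that the surrounding points, and their dilates, predict very little about the small prime factors of a given point.

\subsection{Proofs of theorems}
\subsubsection{Proof of Theorem~\ref{thm:main}}
If $\lim\lambda>0$, apply Proposition~\ref{prop:corr} with all $j_i=0$ and all $I_i$ equal. It shows that the factorial moments of the count tend to those of $X(\lim\lambda)$, whose centered moments of order $m\ge2$ are positive.

If $\lim\lambda=0$, the mean of the count is $\sim\lambda$. For $m\ge2$ and fixed $\varepsilon\in(0,1)$, Lemma~\ref{lem:sieve} below shows that the level set contains $O_m(\varepsilon\delta x)$ distinct $m$-tuples of diameter at most $\varepsilon/\delta$ up to $2x$. Each lies in $(t,t+h]$ for a set of $t$ of measure at most $h$. So the higher factorial moments are $o(\lambda)$, and both centered moments in the theorem are $\sim\lambda$.

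\subsubsection{Proof of Theorem~\ref{thm:gaps}}
Apply Proposition~\ref{prop:corr} with an additional point $n_0$ in the interval $[0,\varepsilon]$, and with the other intervals enlarged or shrunk by $\varepsilon$. Divide by $\varepsilon$ and let $\varepsilon\to0$. This shows that, for uniformly random $n_0\le x$ with $\omega(n_0)=k$, the process $\{\delta(n-n_0):n>n_0,\ \omega(n)=k\}$ has the limiting factorial moments of a Poisson process of intensity $1$. It therefore converges to that process, whose gaps are independent exponential variables.

\subsubsection{Proof of Theorem~\ref{thm:max}}
Let $G(k)=H\,\PP_{n\le x}(\omega(n)\ge k)$. Both probabilities in the first claim are monotone in $k$, and $G(k+1)\asymp G(k)$ for $k\asymp\log\log x$. So it suffices to treat $G(k)\asymp1$. Then $1<z<\infty$ and $\lambda:=\lim\delta H\in(0,\infty)$. By \eqref{eq:SS} and the Hardy--Ramanujan inequality, $\lim G(k)=\lambda\sum_{j\ge0}z^{-j}$, and the levels above $k+j_0$ contribute $O(z^{-j_0})$ to this limit. Apply Proposition~\ref{prop:corr} to the levels $k,\dots,k+j_0$ and let $j_0\to\infty$. Both probabilities tend to $e^{-\lim G(k)}$. The minimum is treated in the same way, with $0<z<1$.

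\section{Sieve and sampling lemmas}\label{sec:lemmas}
\begin{lem}\label{lem:sieve}
There are constants $C_m$ such that, for all basic sets $\cS_i$, all intervals $I_i$ and all $J\subseteq[0,\infty)$,
\begin{equation}\label{eq:sieve0}
\lim\frac1x\#\{(n,h_1,\dots,h_m)\in\ZZ^{m+1}:\ n\in xJ,\ \delta h_i\in I_i,\ n+h_i\in\cS_i,\ h_i\text{ distinct}\}\le C_m|J|\prod_{i=1}^m|I_i|\,\|\cS_i\|.
\end{equation}
Moreover, for each $\eta>0$ there are $B\ge1$ and sets $\cT=\cT_x$ of positive integers with the following properties.
\begin{enumerate}
\item For fixed $d$ and large $x$, we have $dn\in\cT$ if and only if $n\in\cT$.
\item For basic $\cS$ and fixed $\alpha$, we have $\lim(\delta x)^{-1}\#\{n\le\alpha x:n\in\cS\setminus\cT\}\ll_{\cS,\alpha}\eta$.
\item If all $n+h_i$ are required to lie in $\cT$, then \eqref{eq:sieve0} holds with $C_m=(2m)^{Bm}$.
\end{enumerate}
\end{lem}
Cutting $J\subseteq[\alpha,2\alpha]$ into short intervals, we deduce that
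\begin{equation}\label{eq:sieve}
\lim\EE_J\#\{(n_1,\dots,n_m)\text{ distinct}:\ n_i\text{ is counted by }N(\cS_i,I_i;t)\}\le C_m\prod_{i=1}^m3\alpha|I_i|\,\|\cS_i\|.
\end{equation}

\subsection{Proof of Proposition~\ref{prop:corr}, assuming Proposition~\ref{prop:key}}
Let $\cS=\{n:\omega(n)=k+j\}$ and $N(t)=N(\cS,I;t)$. Let $\phi$ be a polynomial in counts $N(\cS_i,I_i;t)$ with $I_i\cap I=\emptyset$. We shall show that
\begin{equation}\label{eq:indep}
\lim\EE_J\,N(t)\phi(t)=z^{-j}|I|\lim\EE_J\,(t/x)\phi(t).
\end{equation}
Implied constants may depend on $j,I,J$ and $\phi$.

For a prime $q$ let $E_q=\{n:v_q(n)=1\}$, $\mu_q=\mu(E_q)\sim z/q$ and $N_q(t)=N(\cS\cap E_q,I;t)$. We claim that for any finite set $\cQ$ of primes and any rationals $r_q\in[R/2,2R]$,
\begin{equation}\label{eq:decouple}
\lim\EE_J\sum_{q\in\cQ}\big(N_q(r_qt)-\mu_qN(r_qt)\big)\phi(t)\ll R\Big(\sum_{q\in\cQ}\mu_q\Big)^{1/2}.
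\end{equation}
Substitute $t'=r_qt$ in the $q$th term; this preserves $dt/t$. The range of $t'$ has logarithmic length $O(1)$. Cut it into intervals, with endpoints in ratio at most $2$, on which $\cQ'=\{q:t'/r_q\in xJ\}$ is constant. On such an interval the integrand is
\[\sum_EN(\cS\cap E,I;t')\Phi_E(t'),\qquad \Phi_E(t')=\sum_{q\in\cQ'}(\one_{E\subseteq E_q}-\mu_q)\phi(t'/r_q),\]
where $E$ runs over the atoms of the algebra generated by the $E_q$. Since the $E_q$ are independent under $\mu$,
\[\sum_E\mu(E)\Phi_E(t')^2\le\sum_{q\in\cQ'}\mu_q\phi(t'/r_q)^2.\]
Apply Proposition~\ref{prop:key} to each atom, and then Cauchy--Schwarz over the atoms and the intervals. This gives \eqref{eq:decouple}.

Let $R$ be a large integer. If $q$ is the $i$th prime, let $q'$ be the $(Ri)$th prime, so that $q'/q\to R$. Let $\cQ$ be the set of primes in $(Q_0,Q_1]$, with $Q_0$ large in terms of $R$, and put $\mathcal L=\sum_{q\in\cQ}\mu_q$. The map $n\mapsto nq'/q$ matches the integers counted by $N_q(t)$ with those counted by $N_{q'}(q't/q)$, apart from multiples of $qq'$ on either side. By \eqref{eq:dilate} and \eqref{eq:sieve}, these multiples contribute $O(q^{-2})$ to the mean against $\phi$. Using \eqref{eq:decouple} with ratios $1$ and then with ratios $q'/q$, we get
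\begin{align*}
\mathcal L\lim\EE_J\,N(t)\phi(t)&=\sum_{q\in\cQ}\lim\EE_J\,N_{q'}(q't/q)\phi(t)+O(1+\mathcal L^{1/2})\\
&=\sum_{q\in\cQ}\mu_{q'}\lim\EE_J\,N(q't/q)\phi(t)+O_R(1+\mathcal L^{1/2}).
\end{align*}
The count $N(rt)$ is taken over an interval of length $\sim r(t/x)|I|/\delta$. By \eqref{eq:SS} and \eqref{eq:goudout}, the difference $r^{-1}N(rt)-z^{-j}|I|t/x$ tends to $0$ in probability as first $x$ and then $r$ tends to infinity. It is bounded in $L^4$ by \eqref{eq:sieve}, so it also tends to $0$ in $L^2$. Since $\mu_{q'}q'/q\sim\mu_q$, letting $Q_1\to\infty$ and then $R\to\infty$ proves \eqref{eq:indep}.

As $J$ may be taken arbitrarily short, induction gives
\[\lim\EE_J\prod_{i=1}^mN(\{\omega=k+j_i\},I_i;t)=\EE_J(t/x)^m\prod_{i=1}^mz^{-j_i}|I_i|\]
for pairwise disjoint $I_i$. When $t/x$ is close to $v>0$, the condition $\delta(n-t)\in I$ agrees with $\delta x\log(n/t)\in I/v$, except on short intervals whose contribution is controlled by Lemma~\ref{lem:sieve}. The same lemma shows that $t\le\varepsilon x$ contributes $O(\varepsilon)$. This proves the proposition for disjoint $I_i$. In general, cut the $I_i$ into intervals of length at most $\varepsilon$, any two of which are equal or disjoint. Tuples with two entries in the same interval contribute $O(\varepsilon)$, and we let $\varepsilon\to0$. \qed

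\subsection{Dilating and sampling}\label{sec:setup}
We begin with two reductions of Proposition~\ref{prop:key}. Put $r_0=1$. If $q$ is such that all $q/r_i$ are positive integers, then $N(\cS_i,I_i;r_it)=N((q/r_i)\cS_i,I_i;qt)$. By \eqref{eq:dilate}, passing from $t$ to $qt$ leaves $\alpha\|\cS_0\|$ unchanged. So we may take all $r_i=1$.

We may also replace each $\cS_i$ by $\cS_i\cap\cT$, provided that the resulting constant $C$ is independent of $\eta$. This is because the counts change with probability $O(\eta)$ and have bounded moments. From now on $\cT$ is fixed, $N_i=N(\cS_i\cap\cT,I_i;t)$, and $f\ge1$ is a bound for the degree of $\phi$.

We choose parameters in this order: a large integer $K$, a small $\varepsilon>0$, a large integer $s$, and a large number $L=4^\kappa$ with $\kappa\in\mathbb N$. The limit in $x$ is always taken first and is suppressed from the notation. The symbol $o(1)$ refers to $L\to\infty$. Implied constants may depend on $\cS_i,I_i,J,\phi,B$ and $K$, but not on $s$ or $L$. Dependence on $\varepsilon$ is displayed.

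Define the \emph{slots}
\[\cP_i=\{p:\ 2^{-i}L<\log p\le2^{1-i}L\},\qquad0\le i\le\kappa.\]
Every slot prime exceeds $e^{\sqrt L}$, so for large $L$ the local conditions in the $\cS_i$ do not involve these primes. The \emph{mark} $a(n)$ is the largest divisor of $n$ composed of slot primes. Call $n$ \emph{rich} if exactly $s$ primes of $\cP_0$ divide it. The $\mu$-measure $\theta$ of this condition tends to $\PP(X(z\log2)=s)>0$. Let $N_*$ be the number of rich integers counted by $N_0$, and put $\bN=(N_0,\dots,N_l,N_*)$.

Let $\cD$ be the set of squarefree products of one prime from $\cP_0$ and $K$ primes from each other slot. Put $Z=\sum_{d\in\cD}1/d$. Then $e^L<d\le e^{(2K+2)L}$ for $d\in\cD$, and $L^{-O(1)}\le Z\le1$. For a squarefree product $M$ of slot primes let $\Delta(M)=\#\{d\in\cD:d\mid M\}$. If $d\in\cD$ divides $M$, let $W_i(M,d)$ be the number of $d'\in\cD$ such that $d'\mid M$, $1/2\le d'/d\le2$, and $d'$ has the same primes as $d$ in $\cP_0,\dots,\cP_{i-1}$.

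\begin{lem}\label{lem:divisors}
For large $K$ there are constants $\gamma=\gamma(K)$ and $\gamma'=\gamma'(K)$, with $\gamma\to\infty$ as $K\to\infty$, for which the following holds. Call a product $M$ of slot primes \emph{regular} if it is squarefree and
\[L^{\gamma-0.01}\le\Delta(M)\le L^{\gamma+0.01},\qquad\omega(M)\le\gamma'\log L.\]
Let $a$ be a mark distributed according to $\mu$, let $d\in\cD$ be independent of $a$ with law $1/(Zd)$, and put $M=ad$. Then $M$ is regular with probability $1-o(1)$. Conditionally on $a$ being rich, with probability at least $1-\varepsilon$ the number $M$ is regular and
\begin{equation}\label{eq:good}
W_i(M,d)\le C_\varepsilon\frac{2^{-i}\Delta(M)}{sL}\qquad(1\le i\le\kappa).
\end{equation}
Here $C_\varepsilon\ge1$ is independent of $s$ and $L$.
\end{lem}
Fix $K$ so that $\gamma\ge4f(2B+4)+11$. Call a pair $(M,d)$ with $d\in\cD$ and $d\mid M$ \emph{good} if $M$ is regular, $M/d$ is rich, and \eqref{eq:good} holds.

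\medskip\noindent\emph{The dilated configuration.} Choose $d$ as in the lemma, independently of $t$, and put $T=dt$. A \emph{point} is an integer $n$ with regular mark such that, for some $0\le i\le l$,
\[\delta x\log(n/T)\in I_i\quad\text{and}\quad n/d'\in\cS_i\cap\cT,\]
where $d'\in\cD$ divides $n$. The set of such $i$ is the \emph{type} of the point. The choice of $d'$ does not matter, because $a(n)$ is squarefree and $\omega(d')$ is constant on $\cD$. Thus the set of points depends only on $T$. The points divisible by $d$ are the integers $dn$ with regular mark for which $n$ is counted by one of the $N_i$.

Cut the range of $T/x$ into finitely many intervals, called \emph{pieces}, on each of which the set
\[\cD^*=\{d'\in\cD:T/d'\in xJ\}\]
is constant. Given the piece, $\log T$ is uniformly distributed and independent of $d$. Put $D=\min\cD^*$, so that $\cD^*\subseteq[D,2D]$. For regular $M$ define
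\[\tau(M)=\frac D{d'}\,\mu(a=M/d'),\qquad d'\in\cD,\ d'\mid M.\]
This is independent of $d'$, since $\mu(a=b)$ is proportional to $z^{\omega(b)}/b$ for squarefree marks $b$. We regard $\tau$ as a measure on regular marks. By \eqref{eq:dilate} and \eqref{eq:sieve}, on each piece
\begin{equation}\label{eq:S}
\EE\#\{(n_1,\dots,n_m)\text{ distinct points}:a(n_i)\in\cU_i\}\le\prod_{i=1}^mO\big(m^B\tau(\cU_i)\big)
\end{equation}
for deterministic sets $\cU_i$ of regular marks. For given $L$ we use only finitely many instances of \eqref{eq:S}, so we may assume that they all hold for the individual $x$ under consideration. Summing over $d'$ first, we have
\begin{equation}\label{eq:mass}
\sum_M\tau(M)\Delta(M)\le DZ,\qquad\sum_{M:\ M/d'\text{ rich}}\tau(M)\Delta(M)\le\theta DZ.
\end{equation}
Put $V=DZL^{-\gamma}$. Then $e^{L/2}\le V\le e^{(2K+2)L}$, and $\sum_M\tau(M)\le VL^{0.01}$. By \eqref{eq:S}, the number of points has $L^m$ norm $O_m(VL^{0.01})$. There are $e^{O(L\log L)}$ regular marks.

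\medskip\noindent\emph{The sample.} Keep each point independently with probability $1/L$. Let $Y$ record the piece and the number of kept points of each mark and type. Let $\xi(M)$ be the number of all points with mark $M$ whose type contains $0$, and put
\[g(M)=\EE(\xi(M)\mid Y).\]
For a random function $\Phi(M,d)$ define
\[\langle\Phi\rangle_\xi=\EE\sum_{M:\ (M,d)\text{ good}}\xi(M)\Phi(M,d),\]
where the expectation is over $t$, $d$ and the sample. Define $\langle\Phi\rangle_g$ in the same way with $g$ in place of $\xi$. Writing $G(M)=\{d\in\cD^*:(M,d)\text{ is good}\}$, we have
\begin{equation}\label{eq:pieces}
\langle\Phi\rangle_\xi=\sum_{\text{pieces }J'}\frac{c(J')}{DZ}\,\EE\Big(\sum_M\xi(M)\sum_{d\in G(M)}\frac Dd\Phi(M,d)\ \Big|\ J'\Big),\qquad\sum_{J'}c(J')\ll L,
\end{equation}
and likewise for $g$. Here $c(J')$ is the ratio of the logarithmic lengths of $J'$ and $J$.

Let $\bN^{M,d}$ be the analogue of $\bN$ which counts only the points $n$ with $\gcd(n,M)=d$. The next lemma allows us to replace $\xi$ by $g$.
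\begin{lem}\label{lem:sample}
For each fixed polynomial $\psi$ of degree at most $2f$,
\[\langle\psi(\bN^{M,d})\rangle_\xi=\langle\psi(\bN^{M,d})\rangle_g+o(1).\]
\end{lem}
This would be useless if the sample revealed the marks of the points. Call a slot prime $p$ \emph{heavy for $d$} if the expected number of points divisible by $dp$, given $Y$, is at least $1/L$. Call $(M,d)$ \emph{heavy} if some prime factor of $M/d$ is heavy for $d$, and \emph{light} otherwise.
\begin{lem}\label{lem:heavy}
We have $\langle\one_{\mathrm{heavy}}\rangle_g\ll_\varepsilon\theta/s+o(1)$.
\end{lem}

\subsection{Proof of Proposition~\ref{prop:key}}
We first pass to rich integers. The additive set function $E\mapsto\EE\,N(\cS_0\cap\cT\cap E,I_0;t)\phi(t)$ on local sets is $O(\mu(E))$ by \eqref{eq:sieve}. It is therefore given by a bounded density with respect to $\mu$. That density can be approximated in $L^1(\mu)$ by functions of finitely many valuations, and these are independent of richness once $L$ is large. Hence
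\[\EE N_*\phi=\theta\,\EE N_0\phi+o(1).\]
Expand $N_*\phi$ as a linear combination of counts of distinct tuples, whose first entry $n$ is counted by $N_*$. By \eqref{eq:sieve} and Lemma~\ref{lem:divisors}, the tuples for which $(da(n),d)$ is not good contribute $O(\varepsilon\theta)$. Those with an entry $n'$ for which $da(n')$ is not regular contribute $o(1)$. So do those in which two entries share a slot prime, because $\sum_{p>e^{\sqrt L}}p^{-2}=o(1)$. With Lemma~\ref{lem:sample} this gives
\begin{equation}\label{eq:step1}
\theta\,\EE N_0\phi=\langle\phi(\bN^{M,d})\rangle_g+O(\varepsilon\theta)+o(1).
\end{equation}
A point with mark $M$ is not itself counted by $\bN^{M,d}$. So Lemma~\ref{lem:sample} and \eqref{eq:sieve} also give
\begin{equation}\label{eq:step2}
\langle\phi(\bN^{M,d})^2\rangle_g\ll\theta,\qquad\langle N_*^{M,d}\rangle_g\le\EE N_*(N_*-1)+o(1)\le C_2\nu^2\theta^2+o(1),
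\end{equation}
where $\nu=3\alpha|I_0|\,\|\cS_0\|$ and $C_2$ is the constant in \eqref{eq:sieve0}, which is independent of $\eta$.

Let $\Lambda$ be the sum of $g(M)$ over those $M$ for which $(M,d)$ is good and light. It is a function of $(Y,d)$. For a light pair, the conditional expectation of the number of points $n$ with $d\mid n$ and $\gcd(n,M)\ne d$ is at most $\omega(M)/L=o(1)$. Hence for every good light pair,
\[\Lambda\le\EE(N_*^{M,d}\mid Y,d)+o(1).\]
Multiply by $g(M)$, sum over these pairs and use \eqref{eq:step2}. We obtain
\begin{equation}\label{eq:L2}
\EE\Lambda^2\le C_2\nu^2\theta^2+o(1).
\end{equation}

By Cauchy--Schwarz, \eqref{eq:step2} and Lemma~\ref{lem:heavy}, heavy pairs contribute $O_\varepsilon(\theta s^{-1/2})+o(1)$ to \eqref{eq:step1}. For a light pair, $\bN^{M,d}=\bN$ unless there is a point $n$ with $d\mid n$ and $\gcd(n,M)\ne d$, or some integer $n'$ counted by $\bN$ has $da(n')$ irregular. The first event has conditional probability $o(1)$ given $(Y,d)$. The second does not depend on $M$ and has probability $o(1)$. By \eqref{eq:L2}, it follows that
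\[\langle\one_{\mathrm{light}}\one_{\bN^{M,d}\ne\bN}\rangle_g=o(1),\qquad\langle\one_{\mathrm{light}}(1+|\bN|)^{2f}\rangle_g=\EE\Lambda(1+|\bN|)^{2f}\ll1.\]
So by Cauchy--Schwarz the light pairs contribute $\EE\Lambda\phi+o(1)$. Inserting this in \eqref{eq:step1} and using \eqref{eq:L2},
\[|\EE N_0\phi|\le C_2^{1/2}\nu(\EE\phi^2)^{1/2}+O(\varepsilon)+O_\varepsilon(s^{-1/2})+o(1).\]
Let $L\to\infty$, then $s\to\infty$, and then $\varepsilon\to0$. \qed

\section{Proofs of the sieve and sampling lemmas}\label{sec:proofs}
\subsection{Proof of Lemma~\ref{lem:sieve}}
We use the decomposition of Erd\H{o}s and Shiu \cite{Shiu}, keeping track of the dependence on $m$ and on the local conditions. We may assume $\cS_i=\{n\in E_i:\omega(n)=k+j_i\}$. Put $\ell=\log\log x$, $w=\exp(\ell^2)$ and $c=1/(8m)$. By \cite[Thm.~07]{HT}, the integers $n\ll x$ whose $w^2$-smooth part exceeds $x^{c/2}$ number $O(xe^{-\sqrt{\log x}})$. Since there are only $(\log x)^{O(m)}$ choices of the $h_i$, we may discard these integers.

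Let $u\ge20m$ be a power of $2$ with $y=x^{1/u}\ge w$. Say that $n$ has \emph{shape $(u,r)$} if $n=bn'$, where $b\le x^{2c}$ is $y^2$-smooth, $n'$ has no prime factor up to $y$, and $\omega(n)-\omega(b)\le r$. Call the shape \emph{strict} if also $b>x^c$.

Let $u_0$ be the least power of $2$ that is at least $20m$. Every remaining $n\ll x$ has shape $(u_0,2u_0)$ or a strict shape $(u,2u)$. To see this, take the least power of two $u\ge u_0$ for which the $x^{1/u}$-smooth part of $n$ is at most $x^c$. If $u>u_0$, multiply this part by further prime factors of $n$ up to $x^{2/u}$ until it exceeds $x^c$.

Fix the $h_i$, shapes $(u_i,r_i)$ and factors $b_i$ of $n+h_i$, and put $y_i=x^{1/u_i}$. The conditions $b_i\mid n+h_i$ confine $n$ to a progression of modulus at most $x^{1/4}$. Within it, the conditions on $(n+h_i)/b_i$ either leave nothing, or remove a proportion $\rho(p)\le m/p$ of the classes modulo each $p\le\max y_i$. We have $\sum_p\rho(p)\log p\le\frac18\log x$. Markov's inequality, applied to the logarithm of a random squarefree number containing each $p$ with probability $\rho(p)$, gives
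\[\sum_{\substack{q\le x^{1/4}\\ q\text{ squarefree}}}\prod_{p\mid q}\frac{\rho(p)}{1-\rho(p)}\ge\frac12\prod_p(1-\rho(p))^{-1}.\]
By the large sieve \cite[Thm.~7.14]{IK}, the number of admissible $n\in xJ$ is therefore at most $3|J|x$ times the natural density of all admissible $n$.

Write $b_i=b_i'b_i''$, where $b_i'$ is the $w$-smooth part. A prime $p>w$ divides at most one $n+h_i$. So the natural density is at most the density of those $n$ for which each $n+h_i$ has $w$-smooth part $b_i'$, multiplied by
\[(1+o(1))\prod_{i=1}^m\frac1{b_i''}\prod_{w<p\le y_i}\Big(1-\frac1p\Big).\]
Given $b_i'$, we have $\omega(b_i'')=q$ with $q=k+j_i-\omega(b_i')-r$ for some $0\le r\le r_i$. With $\Sigma=\sum_{w<p\le x}1/(p-1)$,
\[\sum_{\omega(b_i'')=q}\frac1{b_i''}\le\frac{\Sigma^q}{q!}\ll\frac{z_x^{-q}e^{z_x\Sigma}}{\sqrt{\Sigma}},\]
by the bound for the largest Poisson probability. By \eqref{eq:SS} and Mertens' theorem, the $i$th factor summed over $b_i''$ is at most
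\begin{equation}\label{eq:factor}
C^{r_i+1}u_i\,\delta z_x^{-j_i}\prod_{p\le w}\chi_p(b_i'),\qquad\chi_p(n)=\frac{z_x^{\one_{p\mid n}}}{1+(z_x-1)/p},
\end{equation}
where $C$ depends only on $A$. For a strict shape we have $b_i''>x^{c/2}$, so for any fixed $R$ we may insert the weight $(b_i''x^{-c/2})^{R/\log y_i}$. Since $b_i''$ is $y_i^2$-smooth, this increases $\Sigma$ by $O_R(1)$. It improves \eqref{eq:factor} by a factor $O_R(e^{-Rcu_i/2})$.

Summing over the $b_i'$ and $h_i$ leaves the quantity
\begin{equation}\label{eq:sing}
\delta^m\sum_{h_1,\dots,h_m}\EE_n\prod_{i=1}^m\Big(\one_{E_i}(n+h_i)\prod_{p\le w}\chi_p(n+h_i)\Big),
\end{equation}
where $\EE_n$ is the mean over a period. We bound it as one averages a singular series. Let $Q$ be large and fixed. The local factor at $p>Q$ is $1+O_m(p^{-2})$, unless $p$ divides some $h_i-h_j$, when it is $1+O_m(1/p)$. For fixed $C'$, expanding the product shows that $\prod_{p>Q,\,p\mid h}(1+C'/p)-1$ has mean $O_{C'}(Q^{-1/2})$ over $0<|h|\le H$, for any $H$. By H\"older's inequality, the primes $p>Q$ increase \eqref{eq:sing} by an amount tending to $0$ as $Q\to\infty$. (The factor from $p\le Q$ is $(\log Q)^{O(m)}$.) The $h_i$ equidistribute to every fixed modulus, so the limit of \eqref{eq:sing} is at most $\prod_i|I_i|\mu(E_i)$. Taking $R$ large and summing over shapes proves \eqref{eq:sieve0}.

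It remains to construct $\cT$. For $u=2,4,8,\dots$ and $y=x^{1/u}$, let $F_u$ be multiplicative with $F_u(p^v)=1$ for $p\le\ell$ and, for $p>\ell$,
\[F_u(p^v)=p^{v/\log y}\quad(p\le y),\qquad F_u(p^v)=2\quad(p>y).\]
Let $\cT=\{n:F_u(n)\le u^{B_0}\text{ for all }u\}$, with $B_0$ large. The first property is clear. We have $\sum_{p^v\le X}F_u(p^v)\log p^v\ll X$ for all $X$. Writing $\log n=\sum_{p^v\|n}\log p^v$, we find for $X=\alpha x$ and $k'=k+j$ that
\[\sum_{\substack{n\le X\\\omega(n)=k'}}F_u(n)\log n\ll X\sum_{\substack{n\le X\\\omega(n)=k'-1}}\frac{F_u(n)}n\le X\frac{(\ell+\log u+O(1))^{k'-1}}{(k'-1)!}\ll_{\alpha,j}u^{A+1}\delta x\log x.\]
Markov's inequality and summation over $u$ give the second property, if $B_0$ is large in terms of $\eta$.

Finally, let $u$ be the least power of $2$ with $u\ge(8B_0m)^2$, so that $B_0(\log u)/u\le c$. Every undiscarded $n\in\cT$ has shape $(u,2B_0\log u)$, with $b$ its $y$-smooth part. For this shape the constant in \eqref{eq:factor} is $(2m)^{O_{B_0}(1)}$, which proves the third property. \qed

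\subsection{Proof of Lemma~\ref{lem:divisors}}
Up to an event of probability $o(1)$, we may choose the primes of $d$ independently, with probability proportional to $1/p$ in each slot, and assume that $M$ is squarefree. Let $\omega_i$ be the number of primes of $a$ in $\cP_i$. These variables are independent, and converge in distribution and in moments to $X=X(z\log2)$, uniformly in $i$. Put
\[\Delta_i=\prod_{j=i}^{\kappa}\binom{K+\omega_j}K\quad(1\le i\le\kappa+1),\qquad\text{so that }\Delta(M)=(1+\omega_0)\Delta_1.\]
By Chebyshev's inequality, $M$ is regular with probability $1-o(1)$ if $\gamma=\EE\log\binom{K+X}K/\log4$ and $\gamma'=K+z+1$. Clearly $\gamma\to\infty$ with $K$.

Now condition on $\omega_0=s$. With $\sigma=z/8$ and $K$ large,
\[\EE\bigg(16\Big/\binom{K+\omega_j}K\bigg)^\sigma\le2^{z/2}(2^{-z}+K^{-\sigma})+o(1)\le2^{-z/4}.\]
By Markov's inequality and a union bound, with probability at least $1-\varepsilon/3$ we have
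\begin{equation}\label{eq:decay}
\Delta_i\ll_\varepsilon16^{-i}\Delta_1\qquad(1\le i\le\kappa+1).
\end{equation}
Fix such an $a$. Specify a divisor $d'\ne d$ by the positions of its primes in the list of primes of $a$ and $d$. At most $\Delta_j$ of these patterns differ from $d$ first in the slot $\cP_j$, $j\ge1$. Each omits one of the primes of $d$ in that slot. Given all the other primes, the condition $1/2\le d'/d\le2$ confines the omitted prime to an interval $[y,4y]$. By Chebyshev's estimate this has probability $O(2^j/L)$. Hence, by \eqref{eq:decay},
\[\EE_dW_i(M,d)\ll1+\sum_{j=i}^\kappa\frac{2^j\Delta_j}L\ll_\varepsilon\frac{4^{-i}\Delta_1}L,\]
where we used $1=\Delta_{\kappa+1}\ll_\varepsilon4^{-\kappa}\Delta_1/L$. Since $\Delta_1\le\Delta(M)/s$, Markov's inequality and summation over $i$ give \eqref{eq:good}. \qed

\subsection{Proof of Lemma~\ref{lem:sample}}
Fix a piece and put $F(M)=\sum_{d\in G(M)}(D/d)\psi(\bN^{M,d})$. By \eqref{eq:pieces} it suffices to prove
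\begin{equation}\label{eq:samplegoal}
\EE\sum_M(\xi(M)-g(M))F(M)\ll DZ/L^2.
\end{equation}
Classify the points by their type and by whether they have exactly $s+1$ prime factors in $\cP_0$. By linearity we may assume that $\psi$ counts ordered $m$-tuples of distinct points from prescribed classes, with $m\le2f$. Define $\widehat F(M)$ like $F(M)$, but counting only tuples of kept points, each with weight $L^m$.

Then $\widehat F(M)$ is a function of $Y$. Given $T$, it has mean $F(M)$. Its summands are independent given $T$, because the sets $\{n:\gcd(n,M)=d\}$ are disjoint for distinct $d$.

For $d\in\cD^*$ we have $\tau(\{M:d\mid M\})\le1$. Apply \eqref{eq:S} to $L^2$ points and sum over $d$. Outside an event of probability at most $e^{-L^2}$, no $d\in\cD^*$ divides more than $L^{2B+3}$ points. In that case $\widehat F(M)$ has at most $L^{\gamma+1}$ summands, each at most $L^{2f(2B+4)}$. By Hoeffding's inequality and our choice of $\gamma$,
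\[\PP\big(|\widehat F(M)-F(M)|>L^{\gamma-3}\mid T\big)\le2e^{-L^3}.\]
Take a union bound over the regular marks. On the exceptional event use Cauchy--Schwarz, noting that each fixed moment of the number of points is $e^{O(L)}$. This gives
\[\Big\|\max_M|\widehat F(M)-F(M)|\Big\|_2\ll L^{\gamma-3}.\]
By the definition of $g$, we have $\EE\sum_M(\xi(M)-g(M))\widehat F(M)=0$. Also
\[\Big\|\sum_Mg(M)\Big\|_2\le\Big\|\sum_M\xi(M)\Big\|_2\ll VL^{0.01}.\]
So the left side of \eqref{eq:samplegoal} is $O(VL^{\gamma-2})=O(DZ/L^2)$. \qed

\subsection{Proof of Lemma~\ref{lem:heavy}}
We show that a point lying in many heavy pairs belongs to a very small set of marks with a short description. The sieve does not allow many points to lie in such a set.

We use the following form of the entropy inequality. If $W$ is a discrete random variable with law $\pi$ and Shannon entropy $\mathbf H(W)$, and $X_w$ are random variables with $\EE e^{X_w}\le2$, then
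\begin{equation}\label{eq:entropy}
\EE X_W\le\mathbf H(W)+\log2.
\end{equation}
Indeed, by Jensen's inequality, $\EE(X_W+\log\pi(W))\le\log\sum_w\pi(w)\EE e^{X_w}$.

Fix a piece. Heaviness of a given pair is determined by $Y$, so $\langle\one_{\mathrm{heavy}}\rangle_g=\langle\one_{\mathrm{heavy}}\rangle_\xi$. Let $\cD'$ contain each element of $\cD^*$ with probability $L^{1.9-\gamma}$, independently of one another and of everything else. Put
\[G'(M)=G(M)\cap\cD',\qquad\Delta'(M)=L^{0.9-\gamma}\Delta(M)\in[L^{0.89},L^{0.91}].\]
By \eqref{eq:pieces} it suffices to prove
\begin{equation}\label{eq:heavygoal}
\EE\sum_M\xi(M)\#\{d\in G'(M):(M,d)\text{ heavy}\}\ll_\varepsilon(\theta/s+o(1))VL^{0.9}.
\end{equation}

\medskip\noindent\emph{Balanced marks.} For $1\le i\le\kappa$, divide $G(M)$ into \emph{$i$-classes} according to the primes in $\cP_0,\dots,\cP_{i-1}$. Call $M$ \emph{balanced} if, for each $i$, every $i$-class contains at most $2C_\varepsilon2^{-i}\Delta'(M)/s$ elements of $\cD'$. By \eqref{eq:good} this threshold is at least twice the mean, and it exceeds $L^{0.38}$. Chernoff's inequality shows that each $M$ is unbalanced with probability at most $\exp(-L^{1/3})$. So unbalanced marks contribute negligibly to \eqref{eq:heavygoal}.

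Let $M$ be balanced. There are at most $s+1$ classes for $i=1$, so $|G'(M)|\ll_\varepsilon\Delta'(M)$. Moreover, if $d\in G'(M)$ and $b>1$ divides $M/d$, then
\begin{equation}\label{eq:cover}
\#\{d'\in G'(M):d'\mid db\}\le4C_\varepsilon\frac{\log b}{sL}\Delta'(M).
\end{equation}
To see this, note that $db/d'\le2b$ and $\log b>\sqrt L$. If $\log(2b)\le L$, choose $1\le i\le\kappa$ with $2^{-i}L<\log(2b)\le2^{1-i}L$. Neither $b$ nor $db/d'$ has a prime factor in $\cP_0,\dots,\cP_{i-1}$, so $d'$ lies in the $i$-class of $d$. If $\log(2b)>L$, then $db$ has at most $1+(\log b)/L$ prime factors in $\cP_0$, and $d'$ lies in one of that many $1$-classes. Both cases give \eqref{eq:cover}.

\medskip\noindent\emph{A short description.} Let $\cH$ be the set of pairs $(d,p)$ such that $d\in\cD'$, the prime $p$ is heavy for $d$, and $dp$ divides some point. We claim that
\begin{equation}\label{eq:short}
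\mathbf H(Y,\cH\mid\cD')\ll VL^{0.91}.
\end{equation}
A nonnegative integer variable of mean $u$ has entropy at most $u+u\log(1+1/u)$, which is concave and increasing in $u$. The vector $Y$ has $e^{O(L\log L)}$ entries, of total mean $O(VL^{-0.99})$. Hence $\mathbf H(Y)\ll VL^{0.01}\log L$.

Given $Y$, suppose that the expected number $u$ of points divisible by $dp$ is at least $1/L$. Then the event that such a point exists has entropy $O(u\log L)$. Each point has $O(\log L)$ prime factors in the slots, so
\[\mathbf H(\cH\mid Y,\cD')\ll L^{1.9-\gamma}|\cD^*|\log^2L.\]
Varying the prime in $\cP_0$ shows that a random $d\in\cD$ lies in $[D,2D]$ with probability $O(1/L)$. Thus $|\cD^*|\ll DZ/L$, and \eqref{eq:short} follows.

\medskip\noindent\emph{A small set.} Let $\beta>0$ be chosen below. Let $\cU$ be the set of balanced $M$ for which at least $\beta\Delta'(M)$ elements $d\in G'(M)$ admit a prime $p\mid M/d$ with $(d,p)\in\cH$. This set is determined by $\cH$ and $\cD'$.

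Suppose $M\in\cU$. Take $\lceil\beta\Delta'(M)\rceil\le L$ such elements $d$, and for each take a point divisible by $dp$. After removing repetitions we have distinct points $n_1,\dots,n_m$, with $1\le m\le L$, such that
\[\gcd(n_j,M)=d_jb_j,\qquad d_j\in G'(M),\quad b_j>e^{\sqrt L}.\]
Every chosen $d$ divides some $d_jb_j$. So \eqref{eq:cover} gives
\[\sum_{j=1}^m\log b_j\ge\frac{\beta sL}{4C_\varepsilon}.\]
Since $\omega(M)\ll\log L$, there are $L^{O(1)}$ choices for each pair $(d_j,b_j)$, and the marks divisible by $d_jb_j$ have $\tau$-measure at most $L^{O(1)}/b_j$. We apply \eqref{eq:S} and use $1/b_j\le b_j^{-1/2}e^{-\sqrt L/2}$ to get
\[\PP(M\in\cU\mid\cD')\le e^{-\beta sL/(8C_\varepsilon)}\sum_{m=1}^{L}\big(L^{O(1)}e^{-\sqrt L/2}\big)^m\le e^{-\beta sL/(8C_\varepsilon)}.\]
Put $c_1=2K+3$, $c_2=2c_1(B+1)+2$ and
\[\beta=8C_\varepsilon(c_1+2c_2)/s\ll_\varepsilon1/s.\]
The total mass of $\tau$ is at most $e^{c_1L}$, so $\EE\tau(\cU)\le e^{-2c_2L}$. Hence $\tau(\cU)\le e^{-c_2L}$ outside an event of probability at most $e^{-c_2L}$.

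\medskip\noindent\emph{Few points lie in the small set.} Write $\cN(\cU)$ for the number of points with mark in $\cU$, and let $m_0=\lfloor e^{2c_1L}\rfloor$. If $\cU_0$ is deterministic and $\tau(\cU_0)\le e^{-c_2L}$, then \eqref{eq:S} gives
\[\PP(\cN(\cU_0)\ge m)\le(e^{-L}/2)^m\qquad(m\le m_0).\]
Therefore $\EE\exp(L\min(\cN(\cU_0),m_0))\le2$. Conditioning on $\cD'$ and using \eqref{eq:entropy} and \eqref{eq:short},
\[\EE\big(\one_{\tau(\cU)\le e^{-c_2L}}\min(\cN(\cU),m_0)\big)\ll VL^{-0.09}.\]
The number of points has second moment $O(e^{2c_1L})$. So removing the indicator and the minimum adds $O(1)$, and
\begin{equation}\label{eq:few}
\EE\,\cN(\cU)\ll VL^{-0.09}.
\end{equation}

Finally, suppose that $\xi(M)\ge1$, $d\in G'(M)$ and $(M,d)$ is heavy. If $p\mid M/d$ is heavy for $d$, then $dp$ divides a point, so $(d,p)\in\cH$. Hence a balanced $M\notin\cU$ with $\xi(M)\ge1$ has fewer than $\beta\Delta'(M)$ heavy pairs with $d\in G'(M)$. By \eqref{eq:S} and \eqref{eq:mass}, these marks contribute $O(\beta\theta VL^{0.9})$ to \eqref{eq:heavygoal}. By \eqref{eq:few}, the marks in $\cU$ contribute $O_\varepsilon(VL^{0.82})$. This proves \eqref{eq:heavygoal}. \qed

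\section{Origin of the restriction on \texorpdfstring{$k$}{k}}\label{sec:origin}
This section is informal and is not used in the proofs.

The dilated configuration has $e^{O(L)}$ points, and on tuples of that length the sieve loses a factor $e^{O(L)}$ per point. A typical mark also has size $e^{O(L)}$. For typical points, then, the sieve cannot exclude that the sample determines their marks. A rich mark has size at least $e^{sL}$, and $s$ may be taken large without increasing the sieve loss. This is the source of the factor $1/s$ in Lemma~\ref{lem:heavy}. Restricting one point to be rich costs nothing, since richness at a distant scale is almost independent of any fixed statistic.

The argument needs typical members of the level set to have prime factors in many slots. The slots cannot grow quickly with $x$, because the sieve is applied to tuples whose length is a power of the slot primes, and it says nothing about tuples longer than $\log x$. When $k=o(\log\log x/\log\log\log x)$, almost no integers with $\omega(n)=k$ have a prime factor below $\log x$. That range, which includes the primes, appears to require a different idea.

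\end{document}
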